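# Optimal Finite-Length Scaling in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a discrete memoryless channel $W$ with capacity $I(W)$ and dispersion $V>0$, and fix a target error probability $P_{\rm e}<\frac12$. As the rate $R$ approaches capacity, the shortest code that meets the target has block-length $(1+o(1))\,V(Q^{-1}(P_{\rm e}))^2/(I(W)-R)^2$. Polar codes need a larger power of $1/(I(W)-R)$. Large kernels bring this power arbitrarily close to $2$, but the resulting guarantee still exceeds the optimal block-length by an unbounded factor.

We ask whether efficient decoding has to cost any block-length at all. Our approach follows the fluctuations of the self-information through a recursive transform. We first split these fluctuations into many stages that are almost perfectly correlated. We then give a recursion in which consecutive stages overlap in time, so that the losses of its levels form a convergent series.

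The main result is the following. For every $\eta>0$ and all $R$ close enough to $I(W)$, there are codes of rate $R$, error probability at most $P_{\rm e}$, and block-length $N\le(1+\eta)V(Q^{-1}(P_{\rm e}))^2/(I(W)-R)^2$ that can be encoded and decoded in time polynomial in $N$. The degree of the polynomial depends on $W$, $P_{\rm e}$ and $\eta$.

## I. Introduction

When computation is free, the trade-off between rate and block-length at a fixed error probability is known precisely. Strassen [2] and Polyanskiy, Poor and Verdú [3] showed that, for $V>0$, the best code of length $N$ satisfies
$$NR=NI(W)-\sqrt{NV}\,Q^{-1}(P_{\rm e})+O(\log N).\tag{1}$$
Here $Q=1-\Phi$ is the Gaussian tail function. The dispersion $V$ is the variance of the information density, minimized over capacity-achieving inputs if $P_{\rm e}\le\frac12$ and maximized otherwise.

Hassani, Alishahi and Urbanke [1] asked how close Arıkan's polar codes [4] come to (1). With reliability measured by the union bound, they showed that on binary-input symmetric channels the block-length grows like a power of $1/(I(W)-R)$ between $3.579$ and $6$. A polynomial upper bound was found independently in [5], and the exponent $6$ was later lowered to $4.63$ [6]. The authors of [1] singled out the improvement of this scaling as the most important open problem.

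Large random kernels give the exponent $2+\alpha$, for any $\alpha>0$, with complexity $O(N\log N)$. This was proved for the erasure channel in [7], for binary-input symmetric channels in [8], and for all discrete memoryless channels (DMCs) in [9]. These codes lose $N^{1/2+\alpha'}$ bits, for a small $\alpha'>0$, where (1) loses $\Theta(\sqrt N)$. On the erasure channel, Gaussian elimination attains (1). We know of no published polynomial-time scheme that does so on, say, the binary symmetric channel.

We show that on every DMC with $V>0$, polynomial-time codes come within $\eta\sqrt N$ bits of (1), for any fixed $\eta>0$ (Theorem 8).

Several ingredients are borrowed. Multistage decoding goes back to [10], and recursive random kernels are used in [7]–[9]. The variance of the self-information under the polar transform is studied in [11]. Staggered copies appear in universal polar codes [12], and our decoding order is a wavefront schedule in the sense of [13]. Lemma 6 adapts the sparse expansions used to simulate quantum circuits [14].

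### A. Preliminaries

Logarithms are in base $2$, and the distance between two laws is total variation. We write $\bar Z=Z-\mathbb EZ$ and $\|Z\|_\psi=\inf\{c:\mathbb Ee^{|Z|/c}\le2\}$. We use the inequalities of Hoeffding and Bernstein, the bound $\|Z\|_p\le Cp\|Z\|_\psi$, and the fact that a sum of $k$ independent centered variables has $\psi$-norm at most $C\sqrt k$ times the largest individual norm [15]. The letters $c,C$ denote positive constants that do not depend on $N$.

A length is *admissible* if $N=q2^j$ for integers $j$ and $q\le\log N$. The ratio of consecutive admissible lengths tends to $1$. Throughout, $N$ is large and admissible, and $w$ is the power of two in $[20\log N,40\log N)$. *Efficient* means in time polynomial in $N$.

### B. Sources and Syndrome Codes

A *source* is a pair $(X,Y)$ in which $X$ is a binary vector and $Y$ is known to the decoder. Its *self-information* is $\imath=\imath(X|Y)=-\log\Pr(X|Y)$. Random matrices are counted as part of $Y$, and independent copies use independent matrices. To *pad* $X$ is to append zeros, or fresh uniform bits that the decoder does not see. Padding leaves $\bar\imath$ unchanged.

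A *syndrome code* for $M$ copies of a source is a random linear map of the (possibly padded) copies, together with a decoder that recovers them from the image and the side information. Its *overhead* is the length of the image minus the conditional entropy of the padded copies.

Following Gallager [16], map $\ell=\lceil\log N\rceil$ uniform bits $X$ to an input letter whose law is within $O(1/N)$ of the input law that defines $V$. Let $Y$ be the channel output. We replace $W$ by a rational channel with the same support at distance $O(N^{-3})$. This changes error probabilities by $O(N^{-2})$ and lets us compute posteriors exactly. The resulting *basic source* satisfies
$$\mathbb E\imath=\ell-I(W)+O\Big(\frac{\log N}N\Big),\qquad|\bar\imath|\le C,\qquad\mathbb E\bar\imath^2=V+o(1).$$

Suppose that $N$ copies of the basic source have a syndrome code with overhead $\rho$ and error probability $\epsilon$. Fix matrices and a syndrome value for which the conditional error probability is at most $\epsilon$. Given these, the source bits and the uniform padding bits are uniform on an affine space. Taking this space as the message set gives a channel code with an efficient encoder, average error probability at most $\epsilon$, and
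$$NR\ge NI(W)-\rho-O(\log N).\tag2$$

### C. Random Hashing

Let $G$ be a uniformly random invertible matrix. Two distinct vectors agree in the first $e$ bits of their images with probability at most $2^{-e}$. This gives the leftover hash lemma [17] and the random binning bound:

* **(H1)** If $\imath\ge e+2x$ except with probability $p$, then, given $(Y,G)$, the first $e$ bits of $GX$ are on average within $p+2^{-x}$ of uniform.
* **(H2)** If $\imath\le e-2x$ except with probability $p$, then $X$ can be guessed from these bits and $(Y,G)$ with error probability at most $p+2^{-x}$.

We also use an elementary fact.

* **(H3)** If two laws are within $\epsilon$, their self-informations differ by at most $1$ except with probability $3\epsilon$ under either law. If a variable can be guessed with error probability $\epsilon$, its self-information is below $1$ except with probability $2\epsilon$.

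The *softness* of a law $p$ on $\mathbb F_2^g$ is
$$s(p)=\min_u\|\sqrt p-\sqrt u\|_2^{3/2},$$
where $u$ ranges over the uniform laws on subcubes. It vanishes when the bits are independent and each is either known or uniform.

Let $X=(X_1,\dots,X_g)$, where each $X_d$ has $D$ bits, and put $\imath_d=\imath(X_d|X_{<d},Y)$. *Lockstep hashing* forms the $g$ strands $G_dX_d+G_d'X_{<d}$. The matrices are independent, $G_d$ is uniform among invertible matrices, and $G_d'$ is uniform. The *round* $U_t\in\mathbb F_2^g$ consists of the $t$-th bit of every strand. Let $h_t$ and $s_t$ be the entropy and softness of the law of $U_t$ given $(Y,U_{<t})$. Both are random variables.

Let $\tau_1\le\dots\le\tau_g$ be the slopes of the greatest convex minorant of $d\mapsto\imath_1+\dots+\imath_d$ on $\{0,\dots,g\}$. They lie between $\min_d\imath_d$ and $\max_d\imath_d$, and $\tau_d=\imath_d$ if the $\imath_d$ increase. For $t\in\mathbb Z$ put
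$$f_t=\#\{d:\min(\tau_d,D)>t-1\}.$$
The next lemma, proved in Appendix A, says that strand $d$ looks uniform before time $\tau_d$ and is known afterwards.

**Lemma 1.** *The following hold with constants that depend only on $g$.*

*(a) For $0\le t\le D$ we have $\|\imath(U_{\le t}|Y)-\sum_d\min(\tau_d,t)\|_\psi\le C$.*

*(b) Suppose that, except with probability $p$, all $\tau_d$ are at distance at least $x\ge0$ from an interval $\mathcal J\subseteq[1,D]$. Then*
$$\sum_{t\in\mathcal J}\mathbb E\big[s_t+(h_t-f_t)^2\big]\le C(p+2^{-x/4})^{1/2}.$$
*In particular, the sum over all rounds is at most $C$.*

## II. Problem Formulation

A successive decoder writes $\imath=\imath_1+\dots+\imath_g$ and must succeed at every stage. The optimal code reserves a margin proportional to $\|\bar\imath\|_2$. The successive decoder reserves a margin for each stage, and
$$\sum_d\|\bar\imath_d\|_2\ge\|\bar\imath\|_2.\tag3$$
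Equality requires the stages to be perfectly correlated.

**Question 1.** Can an arbitrary source be cut into many small stages with near equality in (3)?

A recursive construction cuts every stage again at every level. A constant factor lost in (3) at each level already destroys the order $\sqrt N$.

**Question 2.** Is there an efficient recursion whose losses are summable over the levels?

**Question 3.** Can (1) be approached with efficient encoding and decoding?

Section III gives the intuition. The three parts of Section IV answer the three questions in order.

## III. Heuristic Derivation

Nothing in this section is used in the proofs.

By Lemma 1, a hash of length $e$ has self-information close to $\min(\imath,e)$. Hashing therefore clips a nearly Gaussian variable. Clipping at the mean halves the linear response to $\bar\imath$, but creates a nonlinear part of comparable size. Clipping $u$ standard deviations above the mean removes a fraction $Q(u)$ of the response and creates a nonlinear part of relative variance about $2Q(u)/u^2$. Now clip in this way at about $1/Q(u)$ widely separated scales. The removed responses add coherently, while the nonlinear parts add in variance. A constant fraction of the response is thus split off at relative cost $O(1/u^2)$.

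For the recursion, group round $r$ of many copies of a source into a *plane*, and hash it. The hashed plane is uniform up to a threshold and known after it. The threshold fluctuates widely. However, if few copies change from uniform to known in each round, neighboring planes have nearly equal thresholds. We can then reveal all planes in parallel, each shifted by $\Delta$ positions relative to the previous one. At any time the earlier planes are known, the later ones are uniform, and one plane needs inference. A threshold fluctuation $F$ changes the number of uniform planes by about $F/\Delta$. The fluctuation thus passes to the next level linearly, spread over $\Delta$ rounds. Only the error in this linear relation is a loss, and it decreases geometrically with the level.

## IV. Analytical Approach: from Splitting to Optimal Scaling

### A. Splitting the Fluctuations

**Theorem 2.** *Fix $\beta,\epsilon>0$ and positive weights $\theta_1,\dots,\theta_g$ with sum $1$. There is a power of two $\nu$ with the following property. Suppose a source satisfies $\|\bar\imath\|_2\ge1$ and $\|\bar\imath\|_\psi\le\beta\|\bar\imath\|_2$. Let $S$ be the centered self-information of $\nu$ copies, and let $\sigma=\|S\|_2$. Then a random injective linear map sends these copies to $(X_1,\dots,X_g)$, with*
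$$\|\bar\imath_d-\theta_dS\|_8\le\epsilon\sigma\quad\text{for all }d,\qquad\|S\|_8\le2\sigma.$$
*The map increases the length by a factor that is bounded independently of the source.*

*Proof.* First let $g=2$ and $\theta=\theta_1$, and work in $L^2$. Choose a large integer $L$, and define $u>0$ by $\Phi(u)^L=\theta$.

We maintain a block of copies, with centered self-information $S$, and a *retained* linear function of the block, with self-information $\imath'$. Put
$$x=\mathbb E[S\bar\imath']/\mathbb ES^2,\qquad y=\mathbb E\bar\imath'^2/\mathbb ES^2.$$
Initially the block is one copy and all of it is retained, so $x=y=1$.

In one step, take $k$ independent blocks, where $k$ is a power of two. Concatenate their retained parts, and let $\jmath$ be the self-information of the result. Pad with zeros if necessary, apply a random invertible matrix, and retain the first $\lceil\mathbb E\jmath+u\|\bar\jmath\|_2\rceil$ bits. By Lemma 1(a), the new $\imath'$ equals $\mathbb E\jmath+\min(\bar\jmath,u\|\bar\jmath\|_2)$ up to an error of bounded $\psi$-norm.

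As $k$ grows, the normalized pair $(S,\bar\jmath)$ becomes Gaussian and the relevant moments converge. The convergence is uniform over sources, because the normalized $\psi$-norms are bounded in terms of $\beta$ and the previous steps. Hence, up to arbitrarily small errors, the step multiplies $x$ by $\Phi(u)$ and $y$ by $\operatorname{Var}\min(\xi,u)$, where $\xi$ is standard normal. Projecting $\min(\xi,u)=\xi-(\xi-u)_+$ on $\xi$ gives
$$\operatorname{Var}\min(\xi,u)\le\Phi(u)^2+\mathbb E(\xi-u)_+^2\le\Phi(u)^2\big(1+8Q(u)/u^2\big).$$
Here we used $Q(u+v)\le Q(u)e^{-uv}$ and $\Phi(u)\ge\frac12$.

Note that $LQ(u)\le\ln(1/\theta)$. After $L$ steps we therefore have, up to arbitrarily small errors, $x=\theta$ and $y\le\theta^{2-8/u^2}$. Since $u\to\infty$ as $L\to\infty$, the relative error
$$\mathbb E(\bar\imath'-\theta S)^2/\mathbb ES^2=y-2\theta x+\theta^2$$
is as small as we wish. Let $X_1$ be the retained bits, and let $X_2$ consist of all bits discarded along the way. The chain rule gives $\bar\imath_2=S-\bar\imath_1$.

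For general $g$, the second part, with $X_1$ added to its side information, satisfies the hypothesis with a new $\beta$. Split it with weight $\theta_2/(1-\theta_1)$, and continue. Taking copies preserves the relative $L^2$ errors of the earlier parts. Finally, take enough further copies that the normalized eighth moments are close to their Gaussian values, and use $\|\xi\|_8<2$.

The self-information of $n$ bits has standard deviation $O(n)$, so each zero padding costs a bounded factor in length. ∎

### B. Decoding a Smooth Stream

A law is *simple* if it is a product of known bits, uniform bits, and one arbitrary factor on at most $g$ bits. Its softness is that of the last factor.

**Definition 3.** A *stream* is a source whose bits are divided into rounds $U_0,\dots,U_D$, together with a *good event* $\mathcal G$ and a *predictor*. The predictor computes a simple law for $U_t$ from $(Y,U_{<t})$. The stream has *error* $\epsilon$ if $\Pr(\mathcal G^c)\le\epsilon$ and the joint law obtained by drawing the rounds from the predictor is within $\epsilon$ of the true law. It is *exact* if $\epsilon=0$.

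Let $h_t$ and $s_t$ be the entropy and softness of the predicted law, and set them to zero outside $[0,D]$. Put $L_t=(h_t-\mathbb E[h_t|\mathcal G])\mathbb 1_{\mathcal G}$.

**Definition 4.** A stream is *$(n,\mu)$-smooth*, with constant $C_0$, if for every interval $\mathcal J$ of $n$ integers and every integer $x\ge1$,
$$\sum_{t\in\mathcal J}\mathbb E[s_t\mathbb 1_{\mathcal G}]\le C_0\mu,\qquad\sum_{t\in\mathcal J}\mathbb E(L_{t+x}-L_t)^2\le C_0\mu x,\qquad\sup_t|L_{t+x}-L_t|\le C_0\sqrt x.$$

Lemma 1(b) supplies two kinds of exact smooth streams, for every $n$.

* A lockstep hash is $(n,1)$-smooth, because $\sum_t(f_{t+x}-f_t)^2\le g^2x$.
* Consider a segment of rounds of a single strand, with the earlier rounds as side information. Suppose that, except with probability $p$, the threshold $\tau_1$ lies on a prescribed side of the segment at distance at least $y\geq1$. Then the segment is $(n,\mu)$-smooth for $\mu\ge(p+2^{-y/4})^{1/2}$. Indeed, $f$ is deterministic on the segment outside the exceptional event, so its increments contribute $O(px)$.

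**Theorem 5.** *Consider an exact $(n,\mu)$-smooth stream with an efficient predictor and at most $g$ bits per round. Suppose that $w\le D\le w^2$, and that $n\le D$ and $\mu\in[w^{-40},1]$ are powers of two. Take $M\ge\sqrt N$ copies, where $N/M$ is a power of two. Give them delays $\phi_j\in\{1,\dots,n\}$, each used equally often. Suppose the numbers $\gamma_r$ satisfy*
$$\Pr\Big(\sum_jL^{(j)}_{r-\phi_j}\le\gamma_r\ \text{ for all }1\le r\le D+n\Big)\ge1-\epsilon.\tag4$$
*If $\delta\ge1/N$ and $\epsilon+2\delta<1$, then there is an efficient syndrome code with error probability at most $\epsilon+2\delta$ and overhead at most*
$$\sum_r\gamma_r+\frac C\delta\Big(\frac wD\Big)^{1/6}D\sqrt{\frac{\mu MD}{n}},\tag5$$
*where $C$ depends only on $g$ and $C_0$.*

The first term of (5) is what an ideal round-by-round decoder would need. The second term is the price of efficiency.

In the rest of this part, constants may depend on $g$ and $C_0$. We fix a large constant $C_1$, then a large power of two $C_2$, and finally a large power of four $K/w$. Put
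$$\Delta=C_2\sqrt{Kw},\qquad\Gamma=\sqrt{K/\Delta}.$$
Thus $K,\Delta=\Theta(\log N)$, and $\Gamma\ge3$ is as large a constant as we wish. Until $\Gamma$ is chosen, no constant $C$ depends on it. The next two lemmas are proved in Appendix A.

**Lemma 6.** *Let $\pi$ be a product of simple laws on at most $N^2$ bits, with entropy $H$ and total softness at most $C_1K+1$.*

*(a) Its self-information has variance at most $CK$, and is within $C\sqrt{Kw}$ of $H$ except with probability $2^{-w}$.*

*(b) One can efficiently compute a law $\tilde\pi$ within $2^{-w}$ of $\pi$, such that the $\tilde\pi$-mass of any affine subspace can be computed exactly and efficiently.*

*1) Layers.* A *layer* consists of $nK'$ independent copies of an $(n,\mu)$-smooth stream, where $K\le K'\mu\le2K$. Each delay in $\{1,\dots,n\}$ is used $K'$ times. For $1\le r\le T=D+n$, *plane* $r$ is the concatenation of the rounds $U^{(j)}_{r-\phi_j}$.

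Given the earlier planes, the predictors supply a product law $\pi_r$ for plane $r$. If all copies are good, its entropy is
$$H_r=\hat H_r+F_r,\qquad F_r=\sum_jL^{(j)}_{r-\phi_j},$$
where $\hat H_r$ is deterministic. Note that $F_r=0$ for $r\notin[1,T]$.

Hash each plane with an independent random invertible matrix. Let $c_r$ be an integer within $1$ of $H_r$, between $0$ and the length of the plane. The positions in $(c_r-\Delta/8,c_r+\Delta/8]$ form the *window*. The *plane rule* predicts the hashed plane as follows.

* Bits before the window are declared uniform.
* Bits in the window receive their conditional probabilities under $\tilde\pi_r$. A prefix of mass zero gives probability $\frac12$.
* Bits after the window are declared known. They are found by repeatedly taking the more likely next bit under $\tilde\pi_r$. This *completes* the plane.

*2) The derived stream.* Place bit $e$ of hashed plane $r$ in round $e+r\Delta-\lfloor\hat H_r\rfloor$, truncated to $[0,(T+1)\Delta]$. The window of plane $r$ is then centered at time
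$$t_r=r\Delta+c_r-\lfloor\hat H_r\rfloor.$$

The new predictor works on one plane at a time. It declares completed planes known and later planes uniform, and it applies the plane rule to the current plane. When the window ends, it completes the plane, inverts the hash, and feeds the result to the predictors of the copies.

It gives up, declaring all remaining bits uniform, if the next window has already begun or does not lie strictly between the first and last rounds. It also gives up if $\pi_r$ fails a softness test, which accepts values up to $C_1K$ and rejects values above $C_1K+1$.

Write $\mathsf d(r,r')=\|F_r-F_{r'}\|_2/\Delta$.

**Lemma 7.** *Suppose the copies have error $\epsilon$, and $\|F_r\|_\psi\le A\Delta$ for all $r$, where $A\ge3$.*

*(a) For a suitable good event $\mathcal G'$, the derived stream has error at most $C(nK'\epsilon+T^22^{-w})$. On $\mathcal G'$ all copies are good and all planes are completed correctly.*

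*Assume now that this bound is at most $N^{-15}$, that $T\Delta\le N$, and that the layer has at most $N^2$ bits. Let $L'_t$ be the centered entropies of the derived stream. For $1\le\phi\le\Delta$ put*
$$Z_{t,\phi}=\big(L'_{t-\phi}-F_{\lfloor t/\Delta\rfloor}/\Delta\big)\mathbb 1_{\mathcal G'}.$$

*(b) The derived stream is $(\Delta,1)$-smooth with an absolute constant.*

*(c) We have $\|Z_{t,\phi}\|_\psi\le C\sqrt A$ and $|\mathbb EZ_{t,\phi}|\le N^{-2}$.*

*(d) Let $t=r\Delta+u$ and $t'=r'\Delta+u'$ with $0\le u,u'<\Delta$, and put $\chi=\mathsf d(r,r')+|u-u'|/\Delta+w^{-1/2}$. Then*
$$\Big(\frac1\Delta\sum_\phi\mathbb E(Z_{t,\phi}-Z_{t',\phi})^2\Big)^{1/2}\le CA\chi^{1/16}.$$

*Proof of Theorem 5.* We may assume that $C_0$ exceeds the constant in Lemma 7(b).

*Step 1: The recursion.* Group the copies into level-$1$ layers with $K'=K/\mu$. Group their derived streams into level-$2$ layers with $\Delta$ delays, and continue until one layer remains, at some level $k^*$.

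The sizes can be matched exactly. One level uses a value $K'\in[K,2K)$ that absorbs the factor $q$ of $N$. Each of the other $\Theta(\log N/\log\log N)$ levels uses $K'=K$ or $K'=2K$, and these choices realize the remaining power of two.

Let level $k$ have $B_k$ layers, each with $T_k$ planes. Then $B_1=\mu M/(nK)$, $B_{k+1}\le B_k/(K\Delta)$, $T_1\le2D$, and $T_{k+1}=(T_k+2)\Delta\le3\Delta T_k$. Hence
$$T_{k+1}\sqrt{B_k}\le6D\Delta\sqrt{B_1}\,(3/\Gamma)^{k-1}.\tag6$$
Since $k^*=o(\log N)$, induction with Lemma 7(a) bounds every error by $N^52^{-w}\le N^{-15}$. Each predictor is run once, so the total work is polynomial.

By smoothness and Bernstein's inequality, Lemma 7 applies at level $1$ with $A_1=C\sqrt{D/w}$. By part (c), $\|L'_t\|_\psi\le CA_k$ at level $k$. A layer at the next level sums at most $2K\Delta$ such variables, so we may take
$$A_{k+1}=C\Gamma A_k.\tag7$$

*Step 2: Covering numbers.* We claim that, for $0<x\le1$, the integers can be divided into at most $(A_k/x)^{100^k}$ classes of $\mathsf d_k$-diameter at most $x$. At level $1$ this follows from $\mathsf d_1(r,r')^2\le C|r-r'|/w$.

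For the induction, enlarge the constant in (7) if necessary. By Lemma 7(d), both $\mathsf d_{k+1}(t,t')$ and the distance displayed in that lemma are then at most $A_{k+1}\chi^{1/16}$. Put $x'=\frac13(x/A_{k+1})^{16}$.

If $x'\ge w^{-1/2}$, classify $r$ to accuracy $x'$ and $u$ to accuracy $x'\Delta$. This uses at most $(2/x')(A_k/x')^{100^k}$ classes. Otherwise, put each $t\in[0,T_{k+1}]$ in its own class, and all other $t$, for which the variables vanish, in one class. This uses at most $w^{2k+3}\le(1/x')^{4k+6}$ classes. Both counts are at most $(A_{k+1}/x)^{100^{k+1}}$. This proves the claim, and it gives the same bound for the distance in Lemma 7(d).

*Step 3: The loss of one level.* Let $\mathbf F^k_r$ be the sum of $F_r$ over all level-$k$ layers. For $k<k^*$, let $\mathbf Z^k_t$ be the sum of $Z_{t,\phi}$ over these layers, where $\phi$ is the delay given to the derived stream of the layer. On the good event of the top layer,
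$$\mathbf F^{k+1}_t=\mathbf F^k_{\lfloor t/\Delta\rfloor}/\Delta+\mathbf Z^k_t.\tag8$$
Lemma 7(c), Step 2, and the maximal inequality of Appendix B give
$$\mathbb E\max_t|\mathbf Z^k_t|\le z_k:=C\,10^k\sqrt{B_k}\,A_{k+1}^{2/3}.$$
The remainder $C\sqrt{A_k}\log^3N$ in that inequality is absorbed, because either $k\ge\log\log N$ or $B_k\ge N^{1/3}$.

Put $\gamma^1=\gamma$ and
$$\gamma^{k+1}_t=\gamma^k_{\lfloor t/\Delta\rfloor}/\Delta+2^kz_k/\delta\qquad(1\le t\le T_{k+1}),$$
where $\gamma^k$ vanishes outside $[1,T_k]$. By (4), (8) and Markov's inequality, with probability at least $1-\epsilon-2\delta$ the top layer is good and $F_r\le\gamma_r^{k^*}$ for all its planes. Moreover,
$$\sum_r\gamma_r^{k^*}=\sum_r\gamma_r+\frac1\delta\sum_{k<k^*}2^kT_{k+1}z_k.$$
By (6) and (7), the last sum is dominated by a geometric series with ratio $C\Gamma^{-1/3}$. We now fix $\Gamma$ so that this ratio is at most $\frac12$. The sum is then at most $CD\Delta\sqrt{B_1}A_1^{2/3}$, which gives the second term of (5).

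*Step 4: The code.* The syndrome consists of the first $\lceil\hat H_r+\gamma_r^{k^*}\rceil+\Delta/8+1$ bits of each hashed plane of the top layer, or the whole plane if it is shorter. These numbers are positive, since the event of Step 3 has positive probability. On that event the syndrome covers every window, so the decoder completes the planes in order. It then inverts all the hashes.

Under the law generated by a predictor, $\mathbb E\sum_th_t$ is the conditional entropy of the stream. Continuity of entropy in total variation therefore gives $\sum_r\hat H_r\le MH(X|Y)+1$. The remaining $O(T_{k^*}\Delta)$ syndrome bits are absorbed in (5) by (6). ∎

### C. Optimal Scaling for Discrete Memoryless Channels

**Theorem 8.** *Let $W$ be a DMC, let $P_{\rm e}\in(0,1)$, and suppose $V>0$. For every $\eta>0$ there is a constant $c$ such that, for every large admissible $N$, there is a code with average error probability at most $P_{\rm e}$ and*
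$$NR\ge NI(W)-\sqrt{NV}\,\big(Q^{-1}(P_{\rm e})+\eta\big).$$
*The code has a description of at most $N^c$ bits. Given this description, encoding and decoding take time at most $N^c$.*

Since the ratio of consecutive admissible lengths tends to $1$, we obtain the following.

**Corollary 9.** *Let $P_{\rm e}<\frac12$ and $\eta>0$. For all $R<I(W)$ close enough to $I(W)$, rate $R$ and error probability $P_{\rm e}$ are achieved with*
$$N\le(1+\eta)\frac{V(Q^{-1}(P_{\rm e}))^2}{(I(W)-R)^2}$$
*and with complexity polynomial in $1/(I(W)-R)$.*

We make three comments before the proof.

(i) By (1), the factor $1+\eta$ cannot be replaced by $1-\eta$, whatever the complexity.

(ii) The degree $c$ is very large and grows as $\eta$ decreases. We do not obtain one polynomial for all $\eta$. Letting $\eta$ tend to zero slowly gives (1) up to $o(\sqrt N)$ in time $N^{\omega(N)}$, for any prescribed function $\omega(N)\to\infty$.

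(iii) The description consists of matrices, integer offsets and a syndrome value. Its existence is shown by averaging.

*Proof of Theorem 8.* Put $z=Q^{-1}(P_{\rm e})+\eta/2$, and take $\delta>0$ so small that $Q(z)+6\delta<P_{\rm e}$. We choose constants $b$, $g$, $\nu$, $a$, in this order. Here $a$ and $b$ are powers of two. Put
$$m=2^{j_0}=(aw)^2,\qquad\kappa=b\sqrt m.$$
In this proof $C$ depends only on $W$. The constant $C'$ may also depend on $b,g,\nu$, but not on $a$.

*Step 1: Collecting the fluctuations in $O(\log N)$ bits.* Arrange the $N$ copies of the basic source as the leaves of binary trees of height $j_0$. Pad each leaf to $2\kappa$ bits with entropy $E_0$ within $1$ of $\kappa$, and call the result its *core*.

A node at height $j$ concatenates the cores of its children and applies a random invertible matrix. The first $e_j$ bits form its *head*, the next $2\kappa$ bits its *core*, and the rest its *tail*. We choose $e_j$ so that $E_j=2E_{j-1}-e_j$ is within $1$ of $\kappa$. Then $|e_j-\kappa|\le3$.

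Let $\tau$ be the self-information of the input of the node, given the side information and the heads below it. Put $p_j=\Pr(|\tau-2\kappa|>\kappa/2)$. By (H1), the head is within $p_j+2^{-\kappa/5}$ of uniform. By (H2), the input can be guessed from the head and the core with error probability at most $p_j+2^{-\kappa/5}$.

Let $\epsilon_j$ be the sum of these bounds over the internal nodes strictly below a node of height $j$. Thus $\epsilon_1=0$ and
$$\epsilon_{j+1}=2(\epsilon_j+p_j+2^{-\kappa/5}).$$
Working upwards, the heads below the node are jointly within $\epsilon_j$ of uniform. Working downwards, the tails below it can be guessed from these heads and its input with error probability at most $\epsilon_j$.

The self-information of the leaves is the sum of that of the heads, of $\tau$, and of the conditional self-information of the tails. Let $S_j$ be its centered value. By (H3),
$$|\tau-2\kappa-S_j|\le4\quad\text{except with probability }5\epsilon_j.$$
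Hoeffding's inequality gives $p_j\le2\exp(-cb^22^{j_0-j})+5\epsilon_j$. Solving the recursion yields
$$p_j\le\epsilon_{j+1}\le C\exp(-cb^22^{j_0-j})+N^{-1}.\tag9$$

The same argument applies to the self-information $\imath^*$ of a root core given all heads. It shows that $\imath^*=\kappa+S_{j_0}+O(1)$ except with probability $5\epsilon_{j_0+1}$. Also $\|\imath^*\|_\psi\le C\kappa$, since the core has $2\kappa$ bits. For $b$ large we conclude that
$$\|\bar\imath^*\|_2\in(1\pm\delta)\sqrt{mV},\qquad\|\bar\imath^*\|_\psi\le Cb\|\bar\imath^*\|_2.\tag{10}$$

We decode the heads by increasing height, then the root cores, and then the tails by decreasing height. Each stage consists of independent copies of one source. By the chain rule, the overheads of the stages add. Their error probabilities add by the union bound. The posterior of the input of a node is a table of $2^{4\kappa}=N^{O(1)}$ entries, computed from the tables of its children. Hence all exact predictors below are efficient.

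*Step 2: Heads and tails.* A head or tail at height $j$ is a segment of a single strand. Except with probability $p_j$, the threshold $\tau$ lies on a prescribed side of it at distance at least $\kappa/3$. By (9) it is $(\kappa,\mu_j)$-smooth, where $\mu_j$ is the least power of two with
$$\mu_j\ge\max\{\exp(-cb^22^{j_0-j}/2),\,w^{-40}\}.$$

Take $D=2\kappa$, adding empty rounds, and take $n=\kappa$ and $M=N2^{-j}$. The increments of the sum in (4) have variance at most $C\mu_jM|r-r'|/\kappa$. By the maximal inequality, its maximum modulus has mean at most $C\sqrt{\mu_jM}$. Thus (4) holds with $\epsilon=\mu_j^{1/4}$ and $\gamma_r=C\mu_j^{1/4}\sqrt M$.

Apply Theorem 5 with $\mu_j^{1/4}$ in place of $\delta$. The error probability is at most $3\mu_j^{1/4}$, and the overhead is at most
$$Cb\,2^{(j_0-j)/2}\mu_j^{1/4}\sqrt N.$$
For $b$ large, independently of $a$, all heads and tails together have error probability at most $\delta$ and overhead at most $\delta\sqrt N$.

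*Step 3: A stream for the root cores.* Let $g$ be odd. Put $\theta_d=4\min(d,g+1-d)/(g+1)^2$ for $1\le d\le g$, and $\theta_d=0$ otherwise. Then
$$\sum_d\theta_d=1,\qquad\theta_d\le2/g,\qquad|\theta_{d+1}-\theta_d|\le4/g^2.$$
By (10), Theorem 2 applies to the root cores with a value of $\nu$ that does not depend on $a$. With $\Lambda=\lceil\sigma g^{-3/2}\rceil$, we may require
$$\|\bar\imath_d-\theta_dS\|_8\le\Lambda/g.$$
There are $M=N/(m\nu)$ blocks, and $\sigma\sqrt M\in(1\pm\delta)\sqrt{NV}$.

Pad the $X_d$ to a common length $D$ so that $\mathbb E\imath_d=t_0+d\Lambda+O(1)$ for some integer $t_0\ge0$, with $t_0+(g+1)\Lambda\le D\le C'\sigma$. Apply lockstep hashing. The resulting stream has $O(\log N)$ bits in total, so exhaustive search is an efficient exact predictor. Let $n$ be the power of two in $(\Lambda/2,\Lambda]$.

Put $d(r)=\lfloor(r-t_0)/\Lambda\rfloor$. For $1\le\phi\le n$ define $\zeta_{r,\phi}$ by
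$$f_{r-\phi}=\#\{1\le d\le g:d>d(r)\}+\theta_{d(r)}S/\Lambda+\zeta_{r,\phi}.\tag{11}$$

We first show that $\|\zeta_{r,\phi}\|_2\le C$. Except with probability $Cg^{-4}$, we have $|S|\le\sigma\sqrt g/16$ and $|\bar\imath_d-\theta_dS|\le\Lambda/8$ for all $d$. On this event the $\imath_d$ increase, even after we set $\imath_d=t_0+d\Lambda$ for $d\notin[1,g]$. Hence $\tau_d=\imath_d$ for $1\le d\le g$.

Let $d^*$ be the last index with $\imath_{d^*}\le r-\phi-1$. The difference of the two counts in (11) is $d(r)-d^*+O(1)$, and
$$d(r)-d^*=\theta_{d^*}S/\Lambda+O(1).$$
In particular $|d(r)-d^*|\le C(1+\sqrt g\,|S|/\sigma)$. The Lipschitz bound on $\theta$ now gives $|\zeta_{r,\phi}|\le C(1+S^2/\sigma^2)$. Off the event we use $|\zeta_{r,\phi}|\le g+C\sqrt g\,|S|/\sigma$ and the Cauchy–Schwarz inequality. This proves the bound.

Next suppose that $|d(r)|\ge2^ig$ with $i\ge2$. Then $|\zeta_{r,\phi}|\le g$, and $\zeta_{r,\phi}=0$ unless some $|\bar\imath_d|$ exceeds $c2^ig\Lambda$. Since $\|\bar\imath_d\|_8\le C\sqrt g\Lambda$, this has probability at most $C2^{-8i}g^{-3}$. Hence $\|\zeta_{r,\phi}\|_2\le C2^{-4i}$.

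*Step 4: The margins.* Let zone $1$ consist of the $r$ with $|d(r)|<4g$. For $i\ge2$, let zone $i$ consist of those with $2^ig\le|d(r)|<2^{i+1}g$. Zone $i$ has at most $2^{i+2}g\Lambda$ elements, and only a bounded number of zones meet $[1,D+n]$.

If $d(r)=d(r')$, the average over $\phi$ of $(\zeta_{r,\phi}-\zeta_{r',\phi})^2$ is at most $g^2|r-r'|/n$. For the sum over the $M$ blocks, zone $i$ thus has covering number at most $C2^ig^3/x^2$ at scale $x\sqrt M$, for $x\le1$. The maximal inequality gives
$$\mathbb E\max_{r\in\text{zone }i}\Big|\sum_j\bar\zeta^{(j)}_{r,\phi_j}\Big|\le C2^{-3i}\sqrt{M\log g}.$$

By Lemma 1(b), the corresponding centered sum of $h-f$ has variance at most $C'M/n$ for every $r$. Its maximum modulus therefore has mean $O(\sqrt{M\log D/n})=o(\sqrt M)$. By the Berry–Esseen theorem, $\sum_jS^{(j)}\le z\sigma\sqrt M$ with probability $1-Q(z)-o(1)$.

It follows from (11) and Markov's inequality that (4) holds with $\epsilon=Q(z)+2\delta$ and
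$$\gamma_r=\frac{\theta_{d(r)}}\Lambda z\sigma\sqrt M+\frac C\delta2^{-2i}\sqrt{M\log g}\qquad(r\text{ in zone }i).$$
Summing over $r$ gives
$$\sum_r\gamma_r\le\Big(z+\frac C\delta\sqrt{\frac{\log g}g}\Big)\sigma\sqrt M.$$
Choose $g$ so that the right side is at most $(z+\delta)\sigma\sqrt M$.

The stream is $(n,1)$-smooth, with $D/n\le C'$ and $aw/C'\le D\le C'\sigma$. The second term of (5) is thus at most $C'\delta^{-1}a^{-1/6}\sigma\sqrt M$. Choose $a$ so that this is at most $\delta\sigma\sqrt M$.

Altogether, the error probability is at most $Q(z)+5\delta$ and the overhead is at most $(z+O(\delta))\sqrt{NV}$. For $\delta$ small, the theorem follows from (2). ∎

## V. Conclusion

The question behind [1] is how much block-length must be paid for efficient decoding. On every DMC with positive dispersion, and with efficiency understood as polynomial time, the payment is an arbitrarily small fraction of the optimal block-length.

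The codes constructed here are not practical, and three problems remain. The first is to attain (1) up to $o(\sqrt N)$ with a single polynomial. Our degree grows because (5) needs $D\gg\log N$, while the first predictor takes time exponential in $D$. The second is to combine the optimal constant with the $O(N\log N)$ complexity of polar codes. The third is to find the smallest block that can serve in Theorem 2.

## Appendix A: Proofs

We use one elementary inequality twice. Let $p$ be a law on $\mathbb F_2^g$ with self-information $\imath$, and let $u$ be uniform on a subcube of dimension $k$. Then
$$\mathbb E_p\big[(\imath-k)^2e^{|\imath-k|/8}\big]\le C\|\sqrt p-\sqrt u\|_2^{3/2}.\tag{12}$$
Indeed, a point with $u/2\le p\le2u$ contributes at most $C(\sqrt p-\sqrt u)^2$. Any other point contributes at most $Cp^{3/4}$ and satisfies $p\le C(\sqrt p-\sqrt u)^2$.

### 1) Proof of Lemma 1

For $0\le d\le g$ put $\Psi_d(t)=\imath_1+\dots+\imath_d+(g-d)t$. By the definition of the minorant,
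$$\Psi(t):=\min_d\Psi_d(t)=\sum_d\min(\tau_d,t).$$
Consider the vectors that share exactly $d$ initial components with $X$ and produce the same $U_{\le t}$. Let $\mathsf m_d(t)$ be their total probability given $Y$.

Fix $X$ and the original side information, and expose the matrices row by row. Each such vector survives a round with probability at most $2^{-(g-d)}$. Hence $2^{\Psi_d(t)}\mathsf m_d(t)$ is a nonnegative supermartingale that starts at most at $1$.

Now fix instead $X_{\le d}$, the side information and the matrices. Each round has at most $2^{g-d}$ possible values. Hence $2^{-\Psi_d(t)}/\sum_{d'\ge d}\mathsf m_{d'}(t)$ is also such a supermartingale.

Let $\Xi\ge1$ be $g+1$ times the supremum of all these processes. The maximal inequality for supermartingales gives $\Pr(\Xi>x)\le C/x$. Since $\Pr(U_{\le t}|Y)=\sum_d\mathsf m_d(t)$ is within a factor $\Xi$ of $2^{-\Psi(t)}$, part (a) follows.

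Let $\rho_d$ be the posterior probability of the true $X_{\le d}$ after $t$ rounds. If $\tau_d>t$, then $\Psi_{d'}(t)\ge\Psi(t)+\tau_d-t$ for all $d'\ge d$. If $\tau_d\le t$, then $\Psi_{d'}(t)\ge\Psi(t)+t-\tau_d$ for all $d'<d$. Therefore
$$|\rho_d-\mathbb 1\{\tau_d\le t\}|^{1/2}\le\omega_d:=\min\{1,\Xi2^{-|t-\tau_d|/2}\}.\tag{13}$$

Condition on the original side information and on the first $t$ rounds and rows. Write $\mathbb E'$ for the conditional expectation. Let $y_d$ be the largest posterior probability of a value of $X_{\le d}$, with $y_0=1$, and let $v_d$ be the collision probability of $X_{\le d}$. Let $d_0$ be the largest $d$ with $y_d>\frac12$. By (13),
$$(1-y_d)^{1/2}\le2\mathbb E'\omega_d\quad(1\le d\le d_0),\qquad v_d^{3/4}\le\mathbb E'\rho_d^{1/2}\le\mathbb E'\omega_d\quad(d>d_0).\tag{14}$$

Let $p$ be the law of $U_{t+1}$ given the new rows. Let $u$ fix the first $d_0$ bits according to the most likely $X_{\le d_0}$, and be uniform on the others. Then
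$$\|\sqrt p-\sqrt u\|_2^2\le4(1-y_{d_0})+2\sum_\alpha\hat p(\alpha)^2,$$
where the sum is over the nontrivial characters of the last $g-d_0$ bits.

Let $d$ be the last strand used by $\alpha$. Expand $\hat p(\alpha)^2$ over pairs of candidates and average over the new rows. Pairs that differ in $X_{<d}$ contribute zero, because of $G_d'$. Pairs that first differ in $X_d$ contribute at most zero. Thus $\mathbb E'\hat p(\alpha)^2\le v_d$. By Jensen's inequality, (12) and (14),
$$\mathbb E'\big[s_{t+1}+(h_{t+1}-(g-d_0))^2\big]\le C\sum_d\mathbb E'\omega_d.$$

If $\mathbb 1\{d\le d_0\}\ne\mathbb 1\{\tau_d\le t\}$, then either $\omega_d^2\ge\frac12$, or $d\le d_0$ and the true $X_{\le d}$ is not the most likely one. By (14), this has conditional probability at most $C\mathbb E'\omega_d$. We may therefore replace $g-d_0$ by $f_{t+1}$ in the last display.

Finally, the sum of $\omega_d$ over $t$ is always at most $C\log(2\Xi)$. Its sum over the rounds of $\mathcal J$ is at most $C2^{-x/4}$ if the distance condition holds and $\Xi\le2^{x/4}$. Part (b) follows from the Cauchy–Schwarz inequality. ∎

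### 2) Proof of Lemma 6

By (12), a factor of softness $s$ satisfies $\ln\mathbb Ee^{\lambda\bar\imath}\le Cs\lambda^2$ for $|\lambda|\le\frac18$. Summing over the factors gives the variance bound. The Chernoff bound with $\lambda=\pm\frac18\sqrt{w/K}$ completes (a).

For (b), consider a factor $p$ and a subcube that attains its softness. Use the Hadamard basis on the free coordinates of the subcube and the standard basis on the fixed ones. Then $\sqrt u$ is a basis vector, so the coefficients of $\sqrt p$ satisfy $\sum|c|^{3/2}\le1+2^gs(p)$. In the product basis, the coefficients of $\sqrt\pi$ therefore satisfy
$$\sum c^2=1,\qquad\sum|c|^{3/2}\le e^{CK}.$$

Keep the coefficients of modulus at least $x=2^{-4w-8}e^{-2CK}$. There are at most $x^{-2}=N^{O(1)}$ of them. They can be listed one factor at a time, since every partial product of a kept coefficient also has modulus at least $x$. The discarded coefficients have squared norm at most $x^{1/2}e^{CK}=2^{-2w-4}$. It suffices to do these computations with $O(K)$ bits of precision and to round the kept coefficients to rationals.

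Let $\tilde\pi$ be the normalized square of the truncated expansion. Its distance from $\pi$ is at most twice the $L^2$ error, and hence at most $2^{-w}$.

The product of two basis vectors is a rational multiple of a character restricted to a subcube. Its sum over an affine subspace is found by Gaussian elimination. Summing over all pairs of kept vectors gives the $\tilde\pi$-mass of the subspace. ∎

### 3) Proof of Lemma 7

*Step 1: The good event.* Smoothness gives
$$\|F_r-F_{r'}\|_2^2\le2C_0K|r-r'|.\tag{15}$$
It also bounds the mean softness that good copies contribute to a plane by $2C_0K$. Apply Bernstein's inequality, with $C_1$ and $C_2$ large. Except with probability $nK'\epsilon+CT^22^{-w}$, all copies are good, every plane has softness at most $C_1K$, and
$$|F_r-F_{r'}|\le\tfrac\Delta4\sqrt{|r-r'|}\qquad\text{for all }r,r'\in\mathbb Z.\tag{16}$$
Let $\mathcal G'$ be the event that these properties hold and that the plane rule, given the true earlier planes, completes every plane correctly.

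Consider three laws that generate the planes in order. Under $\mathsf A$, plane $r$ is drawn from $\pi_r$. Under $\mathsf B$, it is drawn from $\tilde\pi_r$. Under $\mathsf C$, its hash is drawn by the plane rule. All three use $\pi_r$ if the softness test fails.

The true law is within $nK'\epsilon$ of $\mathsf A$, and $\mathsf A$ is within $T2^{-w}$ of $\mathsf B$. The matrix of plane $r$ is independent of $\pi_r$. For $C_2$ large, Lemma 6(a) and (H1) show that the bits before the window are on average within $C2^{-w}$ of uniform. By (H2) and (H3), at the end of the window the true plane has $\tilde\pi_r$-posterior above $\frac12$ except with probability $C2^{-w}$. In that case it is completed correctly. Summing over planes, $\mathsf B$ is within $CT2^{-w}$ of $\mathsf C$.

Under $\mathsf C$, no plane that passes the softness test is completed incorrectly. This gives the required bound on $\Pr(\mathcal G'^c)$.

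Put $t_r=r\Delta$ for $r\notin[1,T]$. On $\mathcal G'$ we have $|t_r-r\Delta-F_r|\le2$. By (16), consecutive $t_r$ differ by $\Delta\pm(\Delta/4+4)$. The windows are therefore disjoint and ordered, and the predictor never gives up. It assigns every outcome in $\mathcal G'$ the same probability as $\mathsf C$ does, since the two products contain the same factors in a different order. This proves (a).

From now on all errors are at most $N^{-15}$, and the variables whose means we compare are bounded by $N^6$. Changing between the laws above, or conditioning on $\mathcal G'$, has a negligible effect on these means.

*Step 2: Timing.* Let $\vartheta_r(t)$ be the predicted entropy of the bit of plane $r$ scheduled at time $t$, before truncation of the times. Extend it by $1$ before the first bit of the plane and by $0$ after the last. For $r\notin[1,T]$ put $\vartheta_r(t)=\mathbb 1\{t<r\Delta\}$. On $\mathcal G'$, the variable $L'_t$ differs by a deterministic number from
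$$\Theta(t)=\sum_r\big(\vartheta_r(t)-\mathbb 1\{t<r\Delta\}\big).$$

Let $r^*(t)$ be the last $r$ with $t_r\le t$. At most one window contains $t$, so
$$\Theta(t)=t/\Delta-r^*(t)+O(1)=F_{r^*(t)}/\Delta+O(1).\tag{17}$$
Since $r^*(t+x)-r^*(t)\le2x/\Delta+1$, (16) gives
$$|\Theta(t+x)-\Theta(t)|\le C\big(1+\sqrt{x/\Delta}\big).\tag{18}$$

Let $r=\lfloor t/\Delta\rfloor$ and $y=|r-r^*(t-\phi)|$. By (16) and (17), $y\le C+|F_r|/\Delta+\sqrt y/4$. Hence
$$y\le C(1+|F_r|/\Delta),\qquad|\Theta(t-\phi)-F_r/\Delta|\le C\sqrt{1+|F_r|/\Delta}.\tag{19}$$
Up to a negligible shift, $Z_{t,\phi}$ is the variable $\Theta(t-\phi)-F_r/\Delta$, centered on $\mathcal G'$ and set to zero outside it. Part (c) follows.

*Step 3: A single plane.* Work under $\mathsf B$, and condition on the history before plane $r$. This history determines the window. Apply Lemma 1 with $g=1$ to $\tilde\pi_r$. Let $t_r^\circ$ be the resulting threshold, rounded up, converted to a time, and truncated to the closure of the window. Then the total softness in the window has conditional mean at most $C$, and so does
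$$\sum_t\big(\vartheta_r(t)-\mathbb 1\{t\le t_r^\circ\}\big)^2.\tag{20}$$
These two constants are absolute.

By Lemma 6(a) and (H3), $|t_r^\circ-t_r|$ has conditional mean at most $C\sqrt K$. The sum (20) has at most $\Delta\le K$ nonzero terms. The Cauchy–Schwarz inequality therefore gives
$$\mathbb E\,\mathbb 1_{\mathcal G'}\sum_t\big|\vartheta_r(t)-\mathbb 1\{t<r\Delta+F_r\}\big|\le C\sqrt K.\tag{21}$$

*Step 4: Smoothness.* Fix an interval of length $2\Delta+2$. Until the predictor gives up, its windows are disjoint, so an absolutely bounded number of them meet the interval. Whether window $r$ does so is determined by the history before plane $r$. We can therefore sum the conditional bounds of Step 3 over these windows.

This gives the first condition of Definition 4. It also gives the second for $x\le\Delta$, because $\sum_t(\vartheta_r(t+x)-\vartheta_r(t))^2$ is at most $2x$ plus eight times (20). The second condition for $x>\Delta$ and the third condition follow from (18). This proves (b).

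*Step 5: Continuity.* By (c) we may assume $\chi\le1$. Work on $\mathcal G'$, and treat $\phi$ as uniformly random. Compare the term of index $r+i$ in $\Theta(t-\phi)$ with the term of index $r'+i$ in $\Theta(t'-\phi)$. By (21), (15) and $\sqrt K/\Delta\le w^{-1/2}$, their mean absolute difference is at most
$$\frac C\Delta\Big(\sqrt K+\mathbb E|F_{r+i}-F_{r'+i}|+|u-u'|\Big)\le C\chi\sqrt{1+|i|}.$$

The terms with $|i|\le\chi^{-1/4}$ thus contribute at most $C\chi^{1/2}$ in mean. By (19), all other terms vanish except with probability $CA\chi^{1/4}$. Hence $\Theta(t-\phi)-F_r/\Delta$ and $\Theta(t'-\phi)-F_{r'}/\Delta$ differ by at most $\chi^{1/4}$, except with probability $CA\chi^{1/4}$.

By (19), both variables have fourth moment at most $CA^2$. Their mean square difference is therefore at most $CA^{3/2}\chi^{1/8}$. Centering does not increase it, and (d) follows. ∎

## Appendix B: An Auxiliary Lemma

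The following is a form of Dudley's maximal inequality; compare [15, Ch. 8].

**Lemma 10.** *Let $S_t=\sum_{j\le B}\xi_{j,t}$, where $B\le N$ and $t$ takes at most $N^2$ values. Suppose the processes $\xi_j$ are independent and centered, with $\|S_t\|_2\le v$ and $\|\xi_{j,t}\|_\psi\le v'$. Let $\mathcal N(x)$ be the covering number of the index set at scale $x$ in the metric $\|S_t-S_{t'}\|_2$. Then*
$$\mathbb E\max_t|S_t|\le C\int_0^v\sqrt{\log(2\mathcal N(x))}\,dx+Cv'\log^3N.$$

*Proof.* Consider $k\le N^4$ of the sums $S_t$ or their differences, each with standard deviation at most $x$. Truncating their summands at $Cv'\log N$ and recentering changes their expected maximum by at most $v'$. By Bernstein's inequality, their maximum modulus then has mean at most
$$C\big(x\sqrt{\log2k}+v'\log^2N\big).$$
We may assume $v\le Cv'\sqrt N$. Take nets at the scales $v2^{-i}$, down to $v'/N^2$. There are $O(\log N)$ such scales. Write $S_t$ as a telescoping sum along the nets, and apply the displayed bound to the increments at each scale. ∎
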